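\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
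\begin{document}

\title{Hilbert globalizations of families of Harish-Chandra modules and a uniform form of the CW theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a continuous, $C^{r}$, real analytic or holomorphic family of Harish-Chandra modules is locally the $K$--finite part of a family of Hilbert representations that has the same regularity in the operator norm. The parameter space may be any topological space in the continuous case and any reduced complex space in the holomorphic case. It follows that the Casselman-Wallach globalization preserves each of these kinds of dependence. The proof constructs an exact Hilbert globalization functor on the modules of a given growth. It also gives a new proof of the Casselman-Wallach comparison of norms, with a loss of derivatives that depends only on the growth. This settles the Uniform Finiteness Conjecture of Bernstein, Ganguly, Kr\"{o}tz, Kuit and Sayag.
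\end{abstract}

\section{Introduction}

This article is about the way in which the Casselman-Wallach (CW) globalization \cite{Cas,RRG} of a Harish-Chandra module varies with the module. Van der Noort \cite{vdN} treated holomorphic families with one parameter, up to a branched covering. Bernstein and Kr\"{o}tz \cite{BK} gave estimates for the principal series that are locally uniform in the parameter and applied them to holomorphic families. Wallach \cite{W1} proved that a real analytic family has a continuous CW globalization, and in \cite{W2} he went on to the theorem that a holomorphic family over a complex manifold has a holomorphic one. In both of his papers the family must be analytic. The Hilbert families that he constructs are only strongly continuous, and they are identified with the given family only as continuous families.

Our main result (Theorem \ref{main}) is that no regularity is lost, even at the level of Hilbert spaces. Let $\cA$ be any one of the classes continuous, $C^{r}$ ($1\leq r\leq\infty$), real analytic, holomorphic. Then every family of class $\cA$ is locally isomorphic, by an isomorphism of class $\cA$, with the $K$--finite part of a family $\sigma_{x}$ of representations on one Hilbert space such that $x\mapsto\sigma_{x}(g)$ is of class $\cA$ \emph{in the operator norm}. In fact $\sigma_{x}$ is a holomorphic function of finitely many matrix entries of the family. The CW globalizations therefore form a locally trivial Fr\'{e}chet bundle of class $\cA$, and morphisms of families extend to it (Corollary \ref{bundle}). Continuous families may be based on any topological space and holomorphic ones on any reduced complex space. The statement about Hilbert representations goes beyond \cite{W2} for holomorphic families over manifolds as well.

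The method is different from that of the papers just mentioned. We realize a module by its matrix coefficients in a weighted $L^{2}$ space on $G$. For a suitable weight this is an exact functor, and the differential operator that cuts out the realization has closed range (Theorem \ref{exact}). A change of the module is a bounded perturbation of that operator, so the main theorem follows from a Neumann series. The closed range comes from a vanishing theorem in degree one. The same computation in degree zero compares any two Banach globalizations, with a loss of derivatives that is linear in their exponent of growth and independent of the module (Theorem \ref{uniform}). Such a uniform bound was conjectured in \cite{BGKKS}. It was proved there for the discrete series at the constant weight, for the minimal principal series, and for irreducible modules of $SL(2,\mathbb{R})$.

Several of the ideas are borrowed. Weighted $L^{2}$ norms of matrix coefficients are used in \cite[11.6]{RRG} and \cite{W1}. Lemma \ref{present} extends van der Noort's finiteness theorem to continuous families. The vanishing theorem uses the method of H\"{o}rmander \cite{Hor} with a large parameter, as in Witten \cite{Wit}. The convexity behind it is that of Kempf and Ness \cite{KN}. Symbols that live on the nilpotent cone are familiar from Howe \cite{Howe} and Nelson-Venkatesh \cite{NV}; we prove the small amount of calculus that we need.

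The main theorem is local in the parameter, and Corollary \ref{global} gives two global versions. We do not know whether the Fr\'{e}chet bundle of a holomorphic family over a Stein manifold is always globally trivial.

\section{Families of Harish-Chandra modules}

Let $G$ be a real reductive group of inner type in the sense of \cite{RRG}; it need not be linear. Let $K$ be a maximal compact subgroup, $\theta$ the Cartan involution and $\fg=\fk\oplus\fp$ the Cartan decomposition. Fix an invariant form $B$ such that $\langle X,Y\rangle=-B(X,\theta Y)$ is an inner product. Let $\Delta_{K}$ and $\Delta$ be minus the sums of the squares of orthonormal bases of $\fk$ and of $\fg$. The Casimir operator is $\Omega=2\Delta_{K}-\Delta$. Put
\[
\Lambda=(1+\Delta_{K})^{1/2},\qquad|k_{1}\exp X|=|X|\quad(k_{1}\in K,\ X\in\fp).
\]
If $F\subset\hat{K}$ is finite then $e_{F}$ is the projection onto the sum $V(F)$ of the corresponding isotypic components. If $H$ is a unitary $K$--module then $H^{r}$ is the completion of $H_{K}$ in the norm $\Vert\Lambda^{r}v\Vert$, and $H^{\infty}=\bigcap_{r}H^{r}$. The left and right regular representations are $\lambda$ and $\rho$. We write $\partial_{Z}f(g)=\frac{d}{dt}f(\exp(tZ)g)_{|t=0}$.

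A Harish-Chandra module is an admissible finitely generated $(\fg,K)$--module. Its contragredient is $\tilde{V}$ and the pairing is $(v,w)$. We say that $V$ has \emph{growth} $a\geq0$ if $|(\pi(g)v,w)|\leq C_{v,w}e^{a|g|}$ for all $v\in V$, $w\in\tilde{V}$. We use the following standard facts.

\smallskip
(a) A Harish-Chandra module has finite length and has a Hilbert globalization. Its matrix coefficients are real analytic and independent of the globalization. The dimension of the subspace on which $\Lambda\leq N$ is bounded by a polynomial in $N$ \cite[Chapters 3, 4]{RRG}.

(b) Let $S$ be a bounded set of infinitesimal characters. There is a finite $F\subset\hat{K}$ such that every irreducible module with infinitesimal character in $S$ has a $K$--type in $F$ (\cite{vdN}, \cite[\S 6]{W1}). There is an $a$ such that every Harish-Chandra module whose generalized infinitesimal characters lie in $S$ has growth $a$ (\cite{CM}, \cite[4.3]{RRG}).

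(c) If a Harish-Chandra module is contained in the smooth vectors of a Banach representation, then its closure is $G$--invariant and is a globalization of it \cite[1.6, 3.4]{RRG}.

(d) If $E,E'$ are finite dimensional $K$--modules then $\Hom_{K}(E',U(\fg)\otimes_{U(\fk)}E)$ is finitely generated over $Z(\fg)$ \cite[3.4]{RRG}.

(e) Let $\Theta$ be a constant matrix and $j\geq1$. Cutting off a local fundamental solution gives compactly supported matrix valued functions $\psi\in L^{1}$ and $\chi\in C^{\infty}$ such that
\[
f=\psi\ast(\lambda(\Delta)^{j}-\Theta)f+\chi\ast f
\]
for all vector valued distributions $f$ on $G$. If $2j>l+\dim G$ then $\psi$ is $C^{l}$. The same holds on the right.
\smallskip

Throughout, $\cA$ is one of the following classes of maps on $X$: continuous ($X$ a topological space), $C^{r}$ with $1\leq r\leq\infty$ ($X$ a smooth manifold), real analytic ($X$ an analytic manifold), holomorphic ($X$ a reduced complex space). For maps into a Banach space these words refer to the norm topology. On a singular complex space, holomorphic means continuous and holomorphic after composition with every continuous functional.

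\begin{definition}
A family of class $\cA$ based on $X$ is an admissible $K$--module $V$ with Harish-Chandra module structures $V_{x}=(\pi_{x},V)$, $x\in X$, that extend the action of $K$ and are such that $x\mapsto\pi_{x}(Z)v$ is of class $\cA$ for $Z\in\fg$, $v\in V$. A morphism of class $\cA$ consists of $(\fg,K)$--maps $T_{x}$ such that $x\mapsto T_{x}v$ is of class $\cA$ for every $v$.
\end{definition}

The maps in this definition take values in finite dimensional spaces. The contragredient of a family is a family of the same class.

Let $W$ be a continuous family and let $x_{0}\in X$. Choose a bounded open set $S$ containing the infinitesimal characters of $W_{x_{0}}$, and choose $F$ as in (b). Let $V_{\gamma}$ be a representative of $\gamma\in\hat{K}$ and set
\[
P_{\gamma}=U(\fg)\otimes_{U(\fk)}V_{\gamma},\quad E=\bigoplus_{\gamma\in F}V_{\gamma},\quad P=\bigoplus_{\gamma\in F}P_{\gamma},\quad R=\End_{\fg,K}(P).
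\]
By (d) the algebra $R$ is finite over $Z(\fg)$. Fix generators $r_{1}=\Omega,r_{2},\dots,r_{N}$ of it. The finite dimensional space $Y=\Hom_{K}(E,W)=\Hom_{\fg,K}(P,W_{x})$ is a right $R$--module, denoted $Y_{x}$. The action of the generators is a point $y(x)\in\End(Y)^{N}$, and $x\mapsto y(x)$ has the same class as the family.

\begin{lemma}
\label{present}For $x$ near $x_{0}$ the natural map $Y_{x}\otimes_{R}P\rightarrow W_{x}$ is an isomorphism, and the infinitesimal characters of $W_{x}$ lie in $S$. For this it is enough to assume finite generation at $x_{0}$.
\end{lemma}

\begin{proof}
The $R$--module structures on $Y$ form an affine variety. Let $\mathcal{Z}$ be the open subset on which the characters of $Z(\fg)$ lie in $S$. For $y\in\mathcal{Z}$ put $W^{y}=Y\otimes_{R}P$. This is a Harish-Chandra module with infinitesimal characters in $S$, and $\Hom(P,W^{y})=Y$. By (b), each of its non-zero subquotients has a $K$--type in $F$.

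The multiplicity of $\gamma$ in $W^{y}$ is the dimension of $Y\otimes_{R}\Hom(P_{\gamma},P)$. The second factor is finitely presented over $R$, so this dimension is upper semicontinuous in $y$. On the other hand, a map $P_{\gamma}\rightarrow W^{y}$ whose compositions with all maps $P\rightarrow P_{\gamma}$ vanish is zero, because its image has no $K$--type in $F$. Thus the multiplicity is also the rank of
\[
Y\otimes_{\mathbb{C}}\Hom(P_{\gamma},P)\rightarrow\Hom_{\mathbb{C}}(\Hom(P,P_{\gamma}),Y),\qquad\tau\otimes p\mapsto(q\mapsto\tau\cdot pq),
\]
and this rank is lower semicontinuous. Varieties are locally connected. So there is a neighborhood of $y(x_{0})$ in $\mathcal{Z}$ on which all the multiplicities are constant.

If $y(x)$ lies in this neighborhood then $W^{y(x)}\rightarrow W_{x}$ is bijective on the $K$--types in $F$, hence injective. At $x_{0}$ it is also surjective, by (b) applied to the cokernel. Hence $W^{y(x)}$ has the same multiplicities as $W$, and the map is bijective.
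\end{proof}

\section{A convex function and the nilpotent cone}

Let $\fa$ be maximal abelian in $\fp$. Write $\fa=\fa'\oplus\mathfrak{c}$ with $\fa'\subset[\fg,\fg]$ and $\mathfrak{c}$ central. Let $t_{j}$ be orthonormal coordinates on $\mathfrak{c}$ and let $\mathcal{W}$ be the Weyl group. Fix positive restricted roots. Choose a regular dominant $\mu\in(\fa')^{\ast}$ that \emph{lies in no proper subspace spanned by roots}. Set
\[
\varphi(k_{1}\exp(H)k_{2})=f(H)=\log\sum_{w\in\mathcal{W}}e^{w\mu(H)}+\sum_{j}\log\cosh t_{j}(H).
\]
The function $\varphi$ is smooth on $G$ by the $C^{\infty}$ Chevalley theorem \cite{Dad}, and $c|g|-C\leq\varphi(g)\leq C|g|+C$ with $c>0$. We regard it as part of the data attached to $G$. For $X\in\fp$ write $\partial_{X}\varphi(g)=\langle u_{g},X\rangle$ and $\partial_{X}^{2}\varphi(g)=Q_{g}(X)$. Let $\mathcal{J}$ be the closure of the set of pairs $(u_{g},Q_{g})$.

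\begin{lemma}
\label{phi}The first and second derivatives of $\varphi$ along right invariant vector fields are bounded, and so are those along left invariant ones. Let $(u,Q)\in\mathcal{J}$. Then $Q\geq0$. If $Q(X)=0$ with $X\neq0$, then there is an $X'\in\fp$, central in the centralizer of $X$ in $\fg$, with $\langle u,X'\rangle\neq0$.
\end{lemma}

\begin{proof}
By $K$--invariance and density we may take $g=\exp H$ with $H$ in the open positive chamber. Write $X=X_{0}+\sum_{\alpha>0}X_{\alpha}$ with $X_{0}\in\fa$ and $X_{\alpha}\in\fp\cap(\fg_{\alpha}+\fg_{-\alpha})$. The usual formula in polar coordinates says that $u_{g}$ is the gradient of $f$ at $H$ and that
\[
Q_{g}(X)=f''(H)(X_{0},X_{0})+\sum_{\alpha>0}\coth(\alpha(H))\,\alpha(u_{g})\,|X_{\alpha}|^{2}.
\]
Let $p_{w}$ be the probability on $\mathcal{W}$ proportional to $e^{w\mu(H)}$, so that $p_{1}\geq|\mathcal{W}|^{-1}$. The first term of $Q_{g}(X)$ is the variance of $w\mu(X_{0})$ plus $\sum_{j}t_{j}(X_{0})^{2}/\cosh^{2}t_{j}(H)$. Pairing $w$ with $s_{\alpha}w$ gives
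\[
\alpha(u_{g})=\sum_{\langle w\mu,\alpha\rangle>0}p_{w}\langle w\mu,\alpha\rangle\left(1-e^{-\langle w\mu,\check{\alpha}\rangle\alpha(H)}\right).
\]
So the coefficients of the $|X_{\alpha}|^{2}$ lie between two positive constants. This shows that $\mathcal{J}$ is compact and that $Q\geq0$. Since $\varphi$ is $K$--invariant, it bounds the derivatives along right invariant fields. The same formulas apply to $\varphi(g^{-1})$ and bound the other derivatives.

Now let $(u,Q)$ be a limit along a sequence $H_{n}$. We may assume that the $p_{w}$ converge, and that the $\alpha(H_{n})$ and $t_{j}(H_{n})$ converge in $[-\infty,\infty]$. If $Q(X)=0$ then $X\in\fa$. If some $t_{j}(X)\neq0$ then $|t_{j}(H_{n})|\rightarrow\infty$, and the $j$-th basis vector $X'$ of $\mathfrak{c}$ has $\langle u,X'\rangle=\pm1$.

So assume that $X\in\fa'$. Let $I$ be the set of simple roots that stay bounded on $H_{n}$. In the limit $p_{1}>0$, $p_{s_{\alpha}}>0$ for $\alpha\in I$, and $p_{w}>0$ only if $\mu-w\mu$ is in the span of $I$. The variance vanishes and $\mu$ is regular, so $\alpha(X)=0$ for $\alpha\in I$. The roots that vanish on $X$ span a proper subspace, which does not contain $\mu$. Hence there is an $X'\in\fa'$ on which all of these roots vanish and with $\mu(X')\neq0$. This $X'$ is central in the centralizer of $X$, and $\langle u,X'\rangle=\sum p_{w}w\mu(X')=\mu(X')$.
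\end{proof}

\medskip
Let $\mathcal{N}$ be the cone of nilpotent elements of $[\fg,\fg]$. Define $\bm(\zeta)\in\fp$ by $\langle\bm(\zeta),X\rangle=\langle[X,\zeta],\zeta\rangle$, that is, $\bm(\zeta)=-[\zeta,\theta\zeta]$. If $\bm(\zeta)=0$ then $\ad\zeta$ is a normal operator. By homogeneity it follows that $|\bm(\zeta)|\geq c|\zeta|^{2}$ on $\mathcal{N}$, with $c>0$. For $(u,Q)\in\mathcal{J}$, $\kappa>0$ and $\zeta\in\mathcal{N}$ with $|\zeta|^{2}\leq\kappa$, set
\begin{equation}
\Gamma=u-\bm(\zeta),\qquad\sH(X)=Q(X)+2|[X,\zeta]|^{2}-2\kappa^{-1}\langle\bm(\zeta),X\rangle^{2}.\label{GH}
\end{equation}
Let $\sH_{\min}$ be the least eigenvalue of the quadratic form $\sH$ on $\fp$.

\begin{lemma}
\label{convex}There are positive constants $\kappa_{0},c,C$ such that, for $\kappa\geq\kappa_{0}$,
\[
\sH\geq0,\quad\tr\sH\leq C(1+|\zeta|^{2}),\quad|\Gamma|\geq c|\zeta|^{2}-C,\quad\sH_{\min}+|\Gamma|^{2}\geq c(1+|\zeta|^{4}).
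\]
\end{lemma}

\begin{proof}
The Schwarz inequality gives $\sH(X)\geq Q(X)+2(1-|\zeta|^{2}/\kappa)|[X,\zeta]|^{2}$. The first three inequalities follow, and they imply the fourth for $|\zeta|\geq r$ if $r$ is large. Let $|\zeta|\leq r$ and $\kappa\geq2r^{2}$. By compactness it is enough to show that
\[
Q(X)+|[X,\zeta]|^{2}+|u-\bm(\zeta)|^{2}>0\qquad\text{for }|X|=1.
\]
If the sum vanishes, take $X'$ as in Lemma \ref{phi}. Since $\zeta$ commutes with $X$, it commutes with $X'$. Thus $\langle u,X'\rangle=\langle\bm(\zeta),X'\rangle=0$, a contradiction.
\end{proof}

\section{A class of inner products}

Fix homogeneous generators of positive degree for the invariants in $S(\fg)$. Their symmetrizations $z_{j}$ generate $Z(\fg)$. Given a $K$--invariant inner product on a Harish-Chandra module $(\pi,V)$, put $b(Z)=\frac{1}{2}(\pi(Z)+\pi(Z)^{\ast})$.

\begin{definition}
The inner product is regular of size $\beta\geq1$ if the completion $H$ is a globalization of $V$, if $M=\max_{j}\Vert\pi(z_{j})\Vert$ is finite, and if
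\[
\Vert b(Z)\Vert\leq\beta|Z|,\qquad\Vert[\pi(Z'),b(Z)]\Vert\leq\beta^{2}|Z||Z'|\qquad(Z,Z'\in\fg).
\]
\end{definition}

In that case $\Vert\pi(g)\Vert\leq e^{\beta|g|}$. The dual inner product on $\tilde{V}$ is regular of size $3\beta$ with the same $M$, since the conjugate dual action is $\pi-2b$. Let $\bL_{s}=L^{2}(G,e^{-2s\varphi}dg)$. By Lemma \ref{phi}, $\lambda(g)$ and $\rho(g)$ have norm at most $e^{Cs|g|}$ on $\bL_{s}$, and they are unitary for $g\in K$.

\begin{lemma}
\label{regular}A module of growth $a$ has a regular inner product of size $C(1+a)$, where $C$ depends only on $G$.
\end{lemma}

\begin{proof}
Let $w_{i}$ be a basis of a generating subspace $\tilde{V}(F)$ of $\tilde{V}$. Take $s=C(1+a)$ so large that $e^{a|g|}\in\bL_{s}$. Set
\begin{equation}
\Vert v\Vert^{2}=\sum_{i}\int_{G}|(\pi(g)v,w_{i})|^{2}e^{-2s\varphi(g)}dg.\label{norm}
\end{equation}
This imbeds $V$ in the smooth vectors of a finite sum of copies of $(\rho,\bL_{s})$, so the completion is a globalization by (c). Each $z_{j}$ acts on this sum through a constant matrix, determined by the action of $Z(\fg)$ on $\tilde{V}(F)$. Integration by parts shows that $b(Z)$ is the compression to $H$ of multiplication by $s\rho(Z)\varphi$. A second integration by parts and Lemma \ref{phi} bound
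\[
b(Z)\pi(Z')+\pi(Z')^{\ast}b(Z)=[b(Z),\pi(Z')]+2b(Z')b(Z)
\]
by $Cs^{2}|Z||Z'|$.
\end{proof}

\medskip
Fix a regular inner product. For $0<h\leq1$ let $L=1+2h^{2}\Delta_{K}$. Give $h\pi(Z)$, $L^{r/2}$ and $b(Z)$ the orders $1$, $r$ and $0$. A \emph{word} is a product of such operators, and its order is the sum of their orders. If $p(t,\xi)$ is a polynomial on $\mathbb{R}\times\fg$ with matrix coefficients, let $\Op(p)$ be obtained by the substitution
\[
t\mapsto L^{-1/2},\qquad\langle\xi,Z\rangle\mapsto-ih\pi(Z)L^{-1/2},
\]
with any ordering of the factors. We say that $T$ has \emph{symbol} $p$ if $T-\Op(p)=O(h)$ in norm. Put
\[
\mathcal{S}=\{(t,\xi)\in[0,1]\times\mathcal{N}\mid t^{2}+|\xi|^{2}=1\}.
\]

\begin{lemma}
\label{calculus}The following hold uniformly for all modules with given $\beta$ and $M$.

1. A word of order at most $0$ is bounded uniformly in $h$. Interchanging two adjacent factors, not both of the form $b(Z)$, changes it by $O(h)$. In particular symbols are compatible with products and adjoints.

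2. If $p$ is Hermitian and $p\geq c$ on $\mathcal{S}$, then $\re\Op(p)\geq c-o(1)$ as $h\rightarrow0$. This is uniform for $p$ in a bounded set of polynomials of bounded degree.
\end{lemma}

\begin{proof}
Let $X_{i}$ be an orthonormal basis of $\fp$. Since $-\sum X_{i}^{2}=\Delta_{K}-\Omega$,
\[
\sum\Vert\pi(X_{i})v\Vert^{2}=\langle\pi(\Delta_{K}-\Omega)v,v\rangle+2\sum\langle\pi(X_{i})v,b(X_{i})v\rangle.
\]
Hence $\Vert\pi(Z)v\Vert\leq C|Z|\Vert\Lambda v\Vert$, with $C$ depending on $\beta$ and $M$.

Call an operator \emph{banded} if it changes the eigenvalue of $\Delta_{K}^{1/2}$ by a bounded amount. Both $\pi(Z)$ and $b(Z)$ come from $K$--maps $\fg\otimes V\rightarrow V$. They are therefore banded, by the triangle inequality for the norm $(\sum\Vert Z_{j}v\Vert^{2})^{1/2}$ on $\fg\otimes V$, where $Z_{j}$ is an orthonormal basis of $\fk$. Let $q_{n}$ be the spectral projection of $\Delta_{K}^{1/2}$ for $[n,n+1)$, and let $\ell_{n}=(1+2h^{2}n^{2})^{1/2}$. Say that a banded $T$ has order $j$ if $\Vert Tq_{n}\Vert\leq C\ell_{n}^{j}$. This agrees with the orders above. Orders add in products, and operators of order $0$ are bounded.

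On a bounded spectral interval around $n$, the operator $L^{r/2}$ differs from the scalar $\ell_{n}^{r}$ by $O(h\ell_{n}^{r-1})$. So its commutator with an operator of order $j$ is $h$ times an operator of order $j+r-1$. Also $[h\pi(Z),h\pi(Z')]=h\cdot h\pi([Z,Z'])$, and $[h\pi(Z),b(Z')]$ is $h$ times an operator of order $0$. This proves 1.

If 2 fails, it fails along a sequence $(V_{n},h_{n},p_{n})$ with $h_{n}\rightarrow0$ and $p_{n}$ convergent. Consider the $C^{\ast}$--algebra of bounded sequences of operators on the completions of the $V_{n}$, modulo the sequences tending to $0$ in norm. In it the operators substituted for $t$ and $\langle\xi,Z\rangle$ are commuting and self-adjoint. Let $(t,\xi)$ be in their joint spectrum. Then $t\geq0$, and $t^{2}+2|\xi_{\fk}|^{2}=1$ by the definition of $L$. If $z_{j}$ has degree $d$ then $h^{d}\pi(z_{j})L^{-d/2}=O(h)$. So all invariant polynomials without constant term vanish at $\xi$, which means that $\xi\in\mathcal{N}$. In particular $B(\xi,\xi)=0$, that is, $2|\xi_{\fk}|^{2}=|\xi|^{2}$. Thus the joint spectrum lies in $\mathcal{S}$, and the spectral theorem gives a contradiction.
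\end{proof}

\begin{lemma}
\label{symbols}Let $k=2m$ be a positive even integer. For $X\in\fp$ put $\Psi(X)=L^{-m}\pi(X)L^{m}-\pi(X)$. Then $\Psi(X)$ has symbol $k\langle\bm(\xi),X\rangle$. The operators $[\pi(X'),\Psi(X)]$ and $[\pi(X'),\Psi(X)^{\ast}]$ have a common real symbol, which for $X'=X$ is
\[
2k\left(|[X,\xi]|^{2}-\langle\bm(\xi),X\rangle^{2}\right).
\]
\end{lemma}

\begin{proof}
On the leading terms of elements of $U(\fg)$, the commutator with $X$ is differentiation along the flow $e^{\tau\ad X}\xi$. The leading term of $2h^{2}\Delta_{K}$ is $2|\xi_{\fk}|^{2}=|\xi|^{2}-B(\xi,\xi)$, and $B(\xi,\xi)$ is constant along the flow. So $[\pi(X),L]L^{-1}$ has symbol $2\langle\bm(\xi),X\rangle$, and $[\pi(X),[\pi(X),L]]L^{-1}$ has symbol $4|[X,\xi]|^{2}$. The mixed double commutators also have real symbols. Now apply Lemma \ref{calculus} and the Leibniz rule to
\[
\Psi(X)=\sum_{j=1}^{m}L^{-j}[\pi(X),L]L^{j-1},
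\]
using $[\pi(X),L^{-1}]=-L^{-1}[\pi(X),L]L^{-1}$. For the adjoint, note that
\[
[\pi(X'),\Psi(X)^{\ast}]=[\pi(X'),\Psi(X)]^{\ast}-2[b(X'),\Psi(X)]^{\ast},
\]
and that the last term is $O(h)$.
\end{proof}

\section{Two estimates}

Keep the notation of the previous section. Let $\mathcal{C}^{q}(s,k)$ be the Hilbert space of left $K$--equivariant functions $\omega:G\rightarrow\bigwedge^{q}\fp^{\ast}\otimes H^{-k}$ such that
\[
\int_{G}\Vert\Lambda^{-k}\omega(g)\Vert^{2}e^{-2s\varphi(g)}dg<\infty.
\]
Put $\nabla_{Z}=\partial_{Z}-\pi(Z)$. Then $[\nabla_{Z},\nabla_{Z'}]=-\nabla_{[Z,Z']}$. For $Z\in\fk$, equivariance gives $\nabla_{Z}\omega=0$ in degree $0$ and $\nabla_{Z}\omega(X)=-\omega([Z,X])$ in degree $1$. In these two degrees define
\[
d\omega(X)=\nabla_{X}\omega,\qquad d\omega(X,X')=\nabla_{X}\omega(X')-\nabla_{X'}\omega(X),
\]
in the sense of distributions and with maximal domains. These operators are closed and densely defined, and $d^{2}=0$.

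\begin{proposition}
\label{estimates}There are constants $C_{0},\kappa_{0}$, depending only on $G$, with the following properties. Let $V$ have a regular inner product of size $\beta$, and let $k\geq\kappa_{0}s$ be an even integer.

1. If $s\geq C_{0}\beta$, there are a finite $F\subset\hat{K}$ and a constant $C$, depending only on $\beta,M,s,k$, such that
\[
\Vert\Lambda^{-k}v\Vert^{2}\leq C\int_{G}\Vert e_{F}\pi(g)v\Vert^{2}e^{-2s\varphi(g)}dg\qquad(v\in V).
\]

2. If $s\geq C_{0}\beta^{2}$, then $\mathcal{C}^{0}(s,k)\rightarrow\mathcal{C}^{1}(s,k)\rightarrow\mathcal{C}^{2}(s,k)$ is exact. In particular the first map has closed range.
\end{proposition}

\begin{proof}
We fix $s$ and $k=2m$, and choose $h$ last. For fixed $h$, the substitution $\eta=e^{-s\varphi}L^{-m}\omega$ identifies $\mathcal{C}^{q}(s,k)$ with the equivariant part of $L^{2}(G,\bigwedge^{q}\fp^{\ast}\otimes H)$, with an equivalent norm. Use an index $i$ for evaluation at the orthonormal basis $X_{i}$ of $\fp$. The substitution turns $\nabla_{i}$ into
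\[
A_{i}=\nabla_{i}+\Xi_{i},\qquad\Xi_{i}=s\partial_{i}\varphi-\Psi_{i},
\]
and the formal adjoint is $A_{i}^{\ast}=-\nabla_{i}-2b_{i}+\Xi_{i}^{\ast}$.

At $g\in G$ use (\ref{GH}) with $(u,Q)=(u_{g},Q_{g})$, $\kappa=k/s$ and $\zeta=\sqrt{\kappa}\,\xi$. By Lemma \ref{symbols}, $\Xi_{i}$ has symbol $s\Gamma_{i}$. By the same lemma and polarization, $[\nabla_{i},\Xi_{j}^{\ast}]+[\nabla_{j},\Xi_{i}]$ has symbol $2s\sH_{ij}$. The commutators $[\Xi_{i},b_{j}]$ and $[\Xi_{i},\Xi_{j}^{\ast}]$ are $O(h)$. Expanding, we get
\begin{equation}
[A_{i},A_{j}^{\ast}]=\nabla_{[X_{i},X_{j}]}+\Op(2s\sH_{ij})+2[\pi(X_{i}),b_{j}]+O(h).\label{comm}
\end{equation}
The third term has norm at most $2\beta^{2}$.

Let $\eta:G\rightarrow H^{\infty}$ be smooth with compact support. For any operator $A$ with a formal adjoint,
\[
\Vert A\eta\Vert^{2}\geq\Vert(\re A)\eta\Vert^{2}-\tfrac{1}{2}\langle[A,A^{\ast}]\eta,\eta\rangle.
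\]
Since $\re A_{i}=\re\Xi_{i}-b_{i}$, this and (\ref{comm}) give
\begin{equation}
\sum_{i}\Vert A_{i}\eta\Vert^{2}\geq\re\langle\Op(p)\eta,\eta\rangle-(C_{1}\beta^{2}+O(h))\Vert\eta\Vert^{2},\label{basic}
\end{equation}
where $p=\frac{1}{2}s^{2}|\Gamma|^{2}-s\tr\sH$ and $C_{1}$ depends only on $G$. Since $\mathcal{J}$ is compact, Lemma \ref{calculus} applies uniformly in $g$.

\smallskip
I. Proof of 1. At the points of $\mathcal{S}$ with $t=0$ we have $|\zeta|^{2}=\kappa$. If $\kappa_{0}$ and $C_{0}$ are large, Lemma \ref{convex} gives $p\geq s^{2}\geq C_{1}\beta^{2}+3$ at these points. By compactness there is a $C_{2}$ such that $p+C_{2}t^{2}\geq C_{1}\beta^{2}+2$ on $\mathcal{J}\times\mathcal{S}$. For small $h$, which we now fix, (\ref{basic}) becomes
\[
\Vert\eta\Vert^{2}\leq\sum\Vert A_{i}\eta\Vert^{2}+C_{2}\Vert L^{-1/2}\eta\Vert^{2}.
\]
Take $\eta(g)=e^{-s\varphi(g)}L^{-m}\pi(g)v$. It is square integrable because $s\geq C_{0}\beta$, and $A_{i}\eta=0$. We may apply the inequality to it by using the cutoffs $\chi(\varphi/n)$, whose gradients tend to $0$ uniformly. Let $F$ be the set of $K$--types on which $L\leq2C_{2}$. We obtain $\Vert\eta\Vert^{2}\leq2C_{2}\Vert e_{F}\eta\Vert^{2}$.

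Finally, $L^{-m}\pi(X)L^{m}=\pi(X)+\Psi(X)$ has bounded real part. Gronwall's inequality therefore gives $\Vert L^{-m}v\Vert\leq C\Vert L^{-m}\pi(g)v\Vert$ for $|g|\leq1$. Thus $\Vert\Lambda^{-k}v\Vert\leq C\Vert\eta\Vert$, and 1 follows.

\smallskip
II. Proof of 2. Let $\eta=(\eta_{j})$ be a smooth, compactly supported, equivariant $1$--form with values in $H^{\infty}$. Put $\delta\eta=\sum A_{i}^{\ast}\eta_{i}$. Expansion of the squares gives
\[
\Vert d\eta\Vert^{2}+\Vert\delta\eta\Vert^{2}=\sum_{i,j}\Vert A_{i}\eta_{j}\Vert^{2}+\sum_{i,j}\langle[A_{i},A_{j}^{\ast}]\eta_{j},\eta_{i}\rangle.
\]
Keep a fraction $\varepsilon\in(0,1]$ of the first sum and apply (\ref{basic}) to it. Apply (\ref{comm}) to the second sum. Here $[X_{i},X_{j}]\in\fk$, so $\nabla_{[X_{i},X_{j}]}$ acts on $\eta$ with a bound depending only on $G$. The right side is thus at least
\[
\re\langle\Op(2s\sH+\varepsilon p)\eta,\eta\rangle-(C_{3}\beta^{2}+O(h))\Vert\eta\Vert^{2},
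\]
with $C_{3}$ depending only on $G$. Let $c,C$ be as in Lemma \ref{convex} and take $\varepsilon=\min(1,c/4C)$. If $s\geq2/\varepsilon$ then, on $\mathcal{J}\times\mathcal{S}$,
\[
2s\sH+\varepsilon p\geq s\left(\sH_{\min}+|\Gamma|^{2}-\varepsilon\tr\sH\right)\geq cs/2.
\]
So if $C_{0}$ is large and $h$ is small,
\begin{equation}
\Vert\eta\Vert^{2}\leq\Vert d\eta\Vert^{2}+\Vert\delta\eta\Vert^{2}.\label{coercive}
\end{equation}

The forms considered are dense, in the graph norm, among the square integrable forms with $d\eta$ and $\delta\eta$ square integrable. Indeed, the cutoffs in I reduce this to the case of compact support. Up to bounded operators, $d$ and $\delta$ involve only $\nabla$. The substitution $\eta(g)=\pi(g)\eta'(g)$ makes $\eta'$ an $H$--valued form on $K\backslash G$ and makes $\nabla$ ordinary differentiation. Friedrichs' mollifiers, followed by the projections $e_{F}$, then approximate $\eta'$ as required.

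Hence (\ref{coercive}) holds on the intersection of the domains of $d$ and $d^{\ast}$. In a complex of closed densely defined operators this implies exactness \cite[\S 1.1]{Hor}.
\end{proof}

\section{The uniform CW theorem}

\begin{theorem}
\label{uniform}For every $a\geq0$ there is an integer $k\leq C_{G}(1+a)$ with the following property. Let $V,V'$ be Harish-Chandra modules. Let $p,p'$ be the norms of Banach globalizations of them on which $g\in G$ has operator norm at most $Ae^{a|g|}$. If $T:V\rightarrow V'$ is a morphism, then there is a constant $C$ such that
\[
p'(Tv)\leq C\,p(\Lambda^{k}v)\qquad(v\in V).
\]
\end{theorem}

\begin{proof}
The module $V'$ has growth $a$. Give it the inner product (\ref{norm}), of size $\beta=C(1+a)$. Choose $s$ of the form $C(1+a)$ with $s\geq3C_{0}\beta$ and $e^{a|g|}\in\bL_{s}$. Let $l$ be the least even integer with $l\geq\kappa_{0}s$. We have $e_{F}\pi'(g)Tv=Te_{F}\pi(g)v$, and $Te_{F}$ is bounded from $p$ to $\Vert\cdot\Vert$. So Proposition \ref{estimates}.1 gives
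\begin{equation}
\Vert\Lambda^{-l}Tv\Vert\leq C\,p(v).\label{one}
\end{equation}

Let $p^{\ast}$ be the norm on $\tilde{V}'$ dual to $p'$. Then
\[
|(v,\tilde{\pi}'(g)w)|\leq Ae^{a|g|}p'(v)p^{\ast}(w).
\]
Proposition \ref{estimates}.1, applied to $\tilde{V}'$, gives $\Vert\Lambda^{-l}w\Vert\leq Cp^{\ast}(w)$. Also $p'(v)\leq A\sup_{w}|(v,w)|/p^{\ast}(w)$. To see this, average a norming functional for $v$ against a non-negative, $K$--finite approximate identity on $K$. Hence
\begin{equation}
p'(v)\leq C\Vert\Lambda^{l}v\Vert\qquad(v\in V').\label{two}
\end{equation}
Since $T$ commutes with $\Lambda$, (\ref{one}) and (\ref{two}) prove the theorem with $k=2l$.
\end{proof}

\medskip
We record what the constant $C$ depends on. It is bounded in terms of $a$, $A$, the number $M$ of the inner product (\ref{norm}), and the norms of
\begin{equation}
Te_{F}:(V,p)\rightarrow(V',\Vert\cdot\Vert),\qquad e_{F}:(V',\Vert\cdot\Vert)\rightarrow(V',p').\label{data}
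\end{equation}
Here $F$ is a finite set that depends only on $a$ and on a bound for $M$.

The case $T=1$ of the theorem contains the CW theorem in its formulation by norms \cite{BK}. The proof has not used that theorem.

A weight on $G$ is a positive, locally bounded, submultiplicative function $w$. The Sobolev gap of $V$ at $w$ is the infimum of the $r\geq0$ such that $p'(v)\leq Cp(\Lambda^{r}v)$ for any two globalization norms $p,p'$ whose operator growth is $O(w)$ \cite{BGKKS}. Every weight is $O(e^{a|g|})$ for some $a$. We have therefore proved the Uniform Finiteness Conjecture of \cite{BGKKS}:

\begin{corollary}
For each weight $w$, the Sobolev gap is bounded on the class of all Harish-Chandra modules that have a globalization of growth $O(w)$. In particular it is bounded on the unitary dual.
\end{corollary}

We will also use the following consequence of Theorem \ref{uniform} and (c). Let $W$ have a regular inner product, and let $\Phi$ be a $(\fg,K)$--map from $W$ to the smooth vectors of a Banach representation. Then for some $j$,
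\begin{equation}
\Vert\Phi(w)\Vert\leq C\Vert\Lambda^{j}w\Vert.\label{auto}
\end{equation}

\section{An exact Hilbert globalization}

Let $\bL_{s}^{\infty}$ be the space of smooth vectors of $(\lambda,\bL_{s})$. For a Harish-Chandra module $V$ put $W=\tilde{V}$ and
\[
\bT_{s}(V)=\Hom_{\fg,K}(W,\bL_{s}^{\infty}),
\]
with $G$ acting by $\rho$. This is a left exact functor of $V$.

To give it a Hilbert structure, write $W=Y\otimes_{R}P$ as in Lemma \ref{present}. Let $y_{j}\in\End(Y)$ be the action of $r_{j}$, and set $\cH=\Hom_{K}(Y\otimes E,\bL_{s})$. Each $f\in\cH$ extends uniquely to a $(\fg,K)$--map $\hat{f}$ from $Y\otimes P$ to the distributions on $G$. Define
\[
(Df)_{j}(\tau\otimes e)=\hat{f}(\tau\otimes r_{j}e-y_{j}\tau\otimes e),\qquad j=1,\dots,N.
\]
With its maximal domain, $D$ is a closed operator from $\cH$ to $\cH^{\oplus N}$ that commutes with $\rho(G)$. We have $Df=0$ if and only if $\hat{f}$ factors through $W$.

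Since $r_{1}=2\Delta_{K}-\Delta$, the first component of $D$ is $\Theta-\lambda(\Delta)$ with $\Theta$ a constant matrix. So the elements of $\ker D$ are real analytic, and by (e) they take values in $\bL_{s}^{\infty}$. Thus $\bT_{s}(V)=\ker D$ is a Hilbert representation. By (e), each map $\Phi\mapsto\Phi(w)\in\bL_{s}$ is continuous on it. Hence the topology is independent of the presentation, and morphisms induce bounded operators.

\begin{theorem}
\label{exact}There is a constant $C_{G}$ such that the following hold for $s\geq C_{G}(1+a)^{2}$.

1. If $V$ has growth $a$, then $\bT_{s}(V)$ is a Hilbert globalization of $V$. The vector $v$ corresponds to the map $\Phi_{v}(w)(g)=(\pi(g)v,w)$.

2. If $V$ has growth $a$, then $D$ has closed range.

3. The functor $\bT_{s}$ is exact on the category of Harish-Chandra modules of growth $a$.
\end{theorem}

\begin{proof}
Give each module of growth $a$ a regular inner product of size $C(1+a)$. Choose $C_{G}$ so that $e^{a|g|}\in\bL_{s}$ and so that Proposition \ref{estimates}.2 applies for all large even $k$.

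A $K$--map $\Phi$ from $W$ to functions on $G$ is the same thing as an equivariant function $\omega:G\rightarrow W^{\ast}=\prod_{\gamma}V(\gamma)$, by the rule $(\omega,w)=\Phi(w)$. Under this correspondence
\begin{equation}
(\nabla_{Z}\omega,w)=\Phi(Zw)-\lambda(Z)\Phi(w).\label{dict}
\end{equation}
In particular every element of $\ker d$ in $\mathcal{C}^{0}(s,k)$ defines an element of $\bT_{s}(V)$.

\smallskip
I. Proof of 1. Clearly $\Phi_{v}\in\bT_{s}(V)$. If $\Phi\in\bT_{s}(V)$ is right $K$--finite, then $w\mapsto\Phi(w)(1)$ is a $K$--finite functional, hence an element $v$ of $V$. The real analytic functions $\Phi(w)$ and $\Phi_{v}(w)$ have the same Taylor series at each point of $K$. So $\Phi=\Phi_{v}$.

\smallskip
II. Proof of 2. If the range is not closed, there are unit vectors $f_{n}\perp\ker D$ with $Df_{n}\rightarrow0$. Take $\chi$ as in (e) for the first component of $D$. Let $f_{n}'$ be the projection of $\chi\ast f_{n}$ to the $K$--equivariant functions. Then $f_{n}-f_{n}'\rightarrow0$ in $\cH$, and the components of $f_{n}'$ are bounded in $\bL_{s}^{\infty}$.

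The components of $Df_{n}'$ are also bounded in $\bL_{s}^{\infty}$. For every $\chi'\in C_{c}^{\infty}(G)$ we have $\chi'\ast Df_{n}'\rightarrow0$, since $Df_{n}\rightarrow0$ and $f_{n}-f_{n}'\rightarrow0$. Letting $\chi'$ run through an approximate identity, we see that $Df_{n}'\rightarrow0$ in $\bL_{s}^{\infty}$. Thus $\hat{f}_{n}'$ tends to $0$ on each element of the kernel of $Y\otimes P\rightarrow W$.

Compose $\hat{f}_{n}'$ with a fixed $K$--equivariant section of that surjection. We get $K$--maps $\Phi_{n}:W\rightarrow\bL_{s}^{\infty}$ such that each sequence $\Phi_{n}(w)$ is bounded in $\bL_{s}^{\infty}$ and, in $\bL_{s}$,
\begin{equation}
\Phi_{n}(Zw)-\lambda(Z)\Phi_{n}(w)\rightarrow0,\qquad\Phi_{n}(\tau(e))-f_{n}(\tau\otimes e)\rightarrow0.\label{approx}
\end{equation}
The group $G$ acts by $\lambda$ on the Banach space of bounded sequences in $\bL_{s}$ modulo null sequences. The vectors on which this action is continuous form a Banach representation, and $(\Phi_{n})$ is a $(\fg,K)$--map from $W$ to its smooth vectors. By (\ref{auto}),
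\[
\limsup_{n}\Vert\Phi_{n}(w)\Vert\leq C\Vert\Lambda^{j}w\Vert.
\]

Let $\omega_{n}$ correspond to $\Phi_{n}$, and let $e_{\nu}$ be the projection onto the $K$--types with $\Lambda\leq\nu$. By (a) there is a $j'$ such that, for all $\nu\geq1$,
\[
\limsup_{n}\int_{G}\Vert e_{\nu}\omega_{n}\Vert^{2}e^{-2s\varphi}dg\leq C\nu^{2j'}.
\]
We have
\[
\nabla_{X}e_{\nu}\omega_{n}=e_{\nu}\nabla_{X}\omega_{n}+[e_{\nu},\pi(X)]\omega_{n}.
\]
For fixed $\nu$ the first term tends to $0$, by (\ref{dict}) and (\ref{approx}). The operator $[e_{\nu},\pi(X)]$ has norm $O(\nu)$ and involves only $K$--types with $|\Lambda-\nu|\leq C$. Fix an even $k\geq\max(\kappa_{0}s,j'+2)$. Then in $\mathcal{C}^{1}(s,k)$,
\[
\limsup_{n}\Vert de_{\nu}\omega_{n}\Vert\leq C/\nu.
\]
Since $d$ has closed range, the upper limit of the distance from $e_{\nu}\omega_{n}$ to $\ker d$ is at most $C'/\nu$, with $C'$ independent of $\nu$. Pair with the vectors $\tau(e)\in W$ and use (\ref{approx}). For all large $\nu$ we find that
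\[
1=\limsup_{n}\operatorname{dist}(f_{n},\ker D)\leq C''/\nu.
\]
This is a contradiction.

\smallskip
III. Proof of 3. Let $0\rightarrow V'\rightarrow V\rightarrow V''\rightarrow0$ be exact. By Theorem \ref{uniform}, the norms that $V$ induces on $V'$ and $V''$ are equivalent to the chosen ones up to powers of $\Lambda$. By (\ref{auto}) and (a), an element of $\bT_{s}(V'')$ corresponds to an $\omega''$ with $d\omega''=0$ that lies in $\mathcal{C}^{0}(s,k)$ for all large $k$. Lift $\omega''$ to a function $\omega$ by means of the orthogonal complement of $V'$ in $V$. For large $k$, the form $d\omega$ is closed and lies in the space $\mathcal{C}^{1}(s,k)$ of $V'$. By Proposition \ref{estimates}.2 it equals $d\omega'$ for some $\omega'$ in the space $\mathcal{C}^{0}(s,k)$ of $V'$. Then $\omega-\omega'$ is a preimage in $\bT_{s}(V)$.
\end{proof}

\section{Globalization of families}

If $H,H'$ are Hilbert spaces, let $\mathcal{B}_{a}(H,H')$ be the Banach space of strongly continuous functions $\sigma$ from $G$ to the bounded operators $H\rightarrow H'$ with $\sup_{g}e^{-a|g|}\Vert\sigma(g)\Vert<\infty$.

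\begin{definition}
A Hilbert family of class $\cA$ is an admissible unitary $K$--module $H$ together with strongly continuous, finitely generated representations $\sigma_{x}$ of $G$ on $H$ that extend the action of $K$. We require that, locally on $X$ and for some $a$, the map $x\mapsto\sigma_{x}$ be of class $\cA$ into $\mathcal{B}_{a}(H,H)$.
\end{definition}

The $K$--finite part $(d\sigma,H_{K})$ is then a family of class $\cA$. Indeed, given $\gamma$ and a point of $X$, there is a $\chi\in C_{c}^{\infty}(G)$ such that $\sigma_{x}(\chi)$ preserves $H(\gamma)$ and is invertible on it for $x$ near that point. So each $f\in H(\gamma)$ can be written locally as
\begin{equation}
f=\sigma_{x}(\chi)f_{x},\qquad x\mapsto f_{x}\in H(\gamma)\text{ of class }\cA,\label{smoothing}
\end{equation}
and $d\sigma_{x}(Z)f=\sigma_{x}(\lambda(Z)\chi)f_{x}$.

We can now prove the main result.

\begin{theorem}
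\label{main}Let $(\pi,V)$ be a family of Harish-Chandra modules of class $\cA$ based on $X$, and let $x_{0}\in X$. On a neighborhood of $x_{0}$ there are a Hilbert family $(\sigma,H)$ of class $\cA$ and an isomorphism $t:(d\sigma,H_{K})\rightarrow(\pi,V)$ of class $\cA$. They can be chosen to have the following properties.

1. $\sigma_{x}$ is the value at $y(x)$ of a holomorphic map from an open subset of a finite dimensional vector space to some $\mathcal{B}_{a}(H,H)$. Here $y(x)$ is a finite list of matrix entries of operators $\pi_{x}(u)$, $u\in U(\fg)$.

2. For every $x$, the Fr\'{e}chet space of smooth vectors of $\sigma_{x}$ is $H^{\infty}$. For every $r$ there are $r'$ and $a'$ such that $x\mapsto\sigma_{x}$ is of class $\cA$ into $\mathcal{B}_{a'}(H^{r'},H^{r})$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{present} to $W=\tilde{V}$. By (b), the $V_{x}$ with $x$ near $x_{0}$ have a common growth. Take any $s$ as in Theorem \ref{exact} for this growth. The space $\cH$ is independent of $x$, and $\bT_{s}(V_{x})=\ker D_{x}$. By the definition of $D$,
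\[
D_{x}=D+B_{y(x)},\qquad D=D_{x_{0}},
\]
where $B_{y}$ is a \emph{bounded} operator that is linear in $y-y(x_{0})$ and commutes with $\rho(G)$.

Let $H=\ker D$ and let $\Pi$ be the orthogonal projection onto $H$. The range of $D$ is closed by Theorem \ref{exact}. So there is a bounded operator $D^{\dagger}$, commuting with $\rho(K)$, such that $D^{\dagger}D=1-\Pi$ on the domain of $D$ and $\Pi D^{\dagger}=0$. For $y$ near $y(x_{0})$ put
\[
U_{y}=(1+D^{\dagger}B_{y})^{-1}|_{H}:H\rightarrow\cH.
\]
This is a $K$--equivariant isomorphism onto a closed subspace. It is holomorphic in $y$ in the operator norm, and $\Pi U_{y}=1$.

If $D_{x}f=0$ then $(1+D^{\dagger}B_{y(x)})f=\Pi f$. Hence $\ker D_{x}\subset U_{y(x)}H$. Both spaces are closed and $K$--invariant. By Theorem \ref{exact}.1, both have the same finite $K$--multiplicities as $V$. So they are equal, and
\[
\sigma_{x}(g)=\Pi\,\rho(g)\,U_{y(x)}
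\]
is a representation on $H$ that is equivalent with $\bT_{s}(V_{x})$. Since $\Vert\rho(g)\Vert\leq e^{Cs|g|}$, this formula shows that $(\sigma,H)$ is a Hilbert family of class $\cA$ and proves 1.

Define $t_{x}:H_{K}\rightarrow V$ by $\Phi_{t_{x}f}=U_{y(x)}f$. It is a $(\fg,K)$--isomorphism, and we check that it is of class $\cA$. Let $f\in H(\gamma)$. By (\ref{smoothing}),
\[
(U_{y(x)}f)(1)=\int_{G}\chi(g)(U_{y(x)}f_{x})(g)\,dg.
\]
So $(t_{x}f,w)$ is of class $\cA$ for $w\in W(F)$. The same is then true of
\[
(t_{x}f,\tilde{\pi}_{x}(u)w)=(t_{x}\,d\sigma_{x}(\check{u})f,w),
\]
where $u\mapsto\check{u}$ is the principal antiautomorphism of $U(\fg)$. Since $W(F)$ generates $W_{x}$, near any point finitely many of the functionals $\tilde{\pi}_{x}(u)w$ restrict to a basis of $V(\gamma)^{\ast}$. Thus $t$ is of class $\cA$. Its inverse is of class $\cA$ because the isotypic components are finite dimensional.

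For 2, let $u\in U(\fg)$. By (e) there are $j$ and $\psi_{u},\chi_{u}\in C_{c}(G)$ such that $\rho(u)=\rho(\psi_{u})\rho(\Delta)^{j}+\rho(\chi_{u})$. On $\ker D_{x}$ the operator $\rho(\Omega)=\lambda(\Omega)$ is a constant matrix $c_{y}$, linear in $y=y(x)$. Therefore
\[
\rho(u)U_{y}=\rho(\psi_{u})\sum_{i=0}^{j}\binom{j}{i}(-c_{y})^{j-i}U_{y}(2\Delta_{K})^{i}+\rho(\chi_{u})U_{y}.
\]
The right side is a holomorphic function of $y$ with values in the bounded operators $H^{2j}\rightarrow\cH$. It follows that the smooth vectors of $\sigma_{x}$ are $H^{\infty}$, with the same topology. For even $r\geq0$ we have $\Lambda^{r}\in U(\fk)$ and
\[
\Lambda^{r}\sigma_{x}(g)=\Pi\,\rho(g)\,\rho(\Ad(g)^{-1}\Lambda^{r})\,U_{y(x)}.
\]
The coefficients of $\Ad(g)^{-1}\Lambda^{r}$ in a fixed basis of $U(\fg)$ are $O(e^{C|g|})$. This proves 2.
\end{proof}

\medskip
The isomorphism $t$ cannot be omitted. If $(\pi,V)$ is infinite dimensional, then $\pi_{x}=e^{x\Delta_{K}}\pi e^{-x\Delta_{K}}$ is a holomorphic family whose CW globalizations, as subspaces of $\prod_{\gamma}V(\gamma)$, vary with $x$. So the equality of these subspaces stated in \cite[\S 10]{W1} has to be read up to an isomorphism of families. The next result shows that, on smooth vectors, the choices made above do not matter.

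\begin{theorem}
\label{morphisms}Let $(\sigma,H)$ and $(\sigma',H')$ be Hilbert families of class $\cA$, and let $T$ be a morphism of class $\cA$ between their $K$--finite parts. Then, locally on $X$, there is a $k$ such that $x\mapsto T_{x}$ is of class $\cA$ into the bounded operators $H^{k+r}\rightarrow(H')^{r}$ for every $r$.
\end{theorem}

\begin{proof}
Since $T_{x}$ commutes with $\Lambda$, we may take $r=0$. We work on an open set on which both families are of class $\cA$ into spaces $\mathcal{B}_{a}$ with the same $a$.

First suppose that the data are continuous. By Lemma \ref{present}, the inner products (\ref{norm}) on the modules $(d\sigma_{x}',H_{K}')$ can be defined locally with fixed $w_{i}$ and $s$. They depend continuously on $x$. So $M$ and the norms of the operators (\ref{data}) are locally bounded. By Theorem \ref{uniform}, $T_{x}:H^{k}\rightarrow H'$ is locally bounded, with $k$ depending only on $a$. The truncations of $T_{x}$ to finitely many $K$--types therefore converge to it, locally uniformly, as operators $H^{k+1}\rightarrow H'$. This proves the continuous case and the holomorphic case.

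In the $C^{r}$ case, choose local coordinates and a finite $j\leq r$. The Taylor polynomials $\sum_{|\alpha|\leq j}\partial^{\alpha}\sigma_{x}(g)\epsilon^{\alpha}/\alpha!$ form a continuous Hilbert family on $H\otimes\mathbb{C}[\epsilon]/(\epsilon)^{j+1}$, with the same $a$. The same holds for $\sigma'$, and the Taylor polynomials of $T$ form a continuous morphism between the two. Hence all the $\partial^{\alpha}T_{x}:H^{k}\rightarrow H'$ are locally bounded. So the truncations converge together with their derivatives.

In the real analytic case, $\sigma$ and $\sigma'$ extend holomorphically to a connected complex neighborhood of the given point. The extensions are representations by the identity theorem. After shrinking the neighborhood, Lemma \ref{present} shows that they are finitely generated and presents their $K$--finite parts as $Y_{z}\otimes_{R}P$ and $Y_{z}'\otimes_{R}P$, with the same $R$. The $R$--linear maps $Y_{x}\rightarrow Y_{x}'$ induced by $T_{x}$ extend holomorphically and remain $R$--linear. They define a holomorphic morphism that extends $T$, and the holomorphic case applies.
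\end{proof}

\medskip
The space $H^{\infty}$ in Theorem \ref{main} is the CW globalization of each $(d\sigma_{x},H_{K})$. Applying Theorem \ref{morphisms} to the transition maps and to morphisms of families, we obtain

\begin{corollary}
\label{bundle}The CW globalizations of the members of a family of class $\cA$ form, canonically, a locally trivial $K$--equivariant Fr\'{e}chet bundle of class $\cA$ over $X$. The action of $G$ is of class $\cA$ in the parameter and has local uniform moderate growth. Every morphism of class $\cA$ extends uniquely to a morphism of class $\cA$ of these bundles.
\end{corollary}

\begin{corollary}
\label{global}1. A continuous family based on a paracompact Hausdorff space $X$ is isomorphic, over all of $X$, with the $K$--finite part of a continuous family of CW representations on one Fr\'{e}chet space that has local uniform moderate growth.

2. A holomorphic family based on a contractible Stein manifold $X$, whose members all have the same growth $a$, is isomorphic over all of $X$ with the $K$--finite part of a holomorphic Hilbert family.
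\end{corollary}

\begin{proof}
1. Cover $X$ by open sets with data $(H_{i},t_{i})$ as in Theorem \ref{main}, and let $\epsilon_{i}$ be a subordinate locally finite partition of unity. Put
\[
\Vert v\Vert_{x}^{2}=\sum_{i}\epsilon_{i}(x)\Vert t_{i,x}^{-1}v\Vert^{2}.
\]
Fix a $K$--invariant inner product on $V$, with completion $H_{0}$. Taking positive square roots on each $K$--type gives $K$--maps $t_{x}$, continuous in $x$, that are isometric from this inner product to $\Vert\cdot\Vert_{x}$. By Theorem \ref{morphisms} we have locally
\[
C^{-1}\Vert\Lambda^{-k}f\Vert\leq\Vert t_{i,x}f\Vert_{x}\leq C\Vert\Lambda^{k}f\Vert.
\]
So $t_{x}^{-1}t_{i,x}$ and its inverse are locally bounded with a loss of $k$ derivatives. They are continuous on each $K$--type, hence continuous in norm with a loss of $k+1$ derivatives. These maps carry the local families to a single family on $H_{0}^{\infty}$, whose $K$--finite part is $t_{x}^{-1}\pi_{x}t_{x}$.

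2. Use one value of $s$ in all the charts of Theorem \ref{main}. Near a point common to two charts, construct a third one whose set $F$ contains the other two. The transition map from the third chart to either of the others is $U_{y(x)}$, followed by a fixed restriction map and a fixed projection. It is a family of bounded bijections that is holomorphic in norm, so the same is true of its inverse. Thus the $\bT_{s}(V_{x})$ form a holomorphic Hilbert bundle. Its structure group is the complex Banach Lie group of invertible operators that commute with $K$. The bundle is topologically trivial because $X$ is contractible. By Bungart's theorem \cite{Bun}, a topologically trivial holomorphic principal bundle over a Stein manifold, with a complex Banach Lie group as structure group, is holomorphically trivial.
\end{proof}

\end{document}
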